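\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\op}{\operatorname{int}\Delta}
\newcommand{\Sel}{\operatorname{Sel}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Polynomial hulls with $\C$-convex fibers]{Polynomial hulls and
$H^\infty$ control for an arbitrary $\C$-convex constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the unit circle and let $K\subset\Gamma\times\C^n$ be a
compact set with $\C$-convex fibers. We prove that $\widehat K\setminus K$ is
a union of graphs of bounded analytic functions on the disk, and that the
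fibers of the hull $\widehat K$ are $\C$-convex. No regularity is required of
the fibers or of the way they vary. The statement fails for fibers which are
merely hypoconvex and homeomorphic to a closed ball. We deduce a duality
theorem for the associated $H^\infty$ control problem, and uniqueness of its
solution when the optimal constraint set has $C^1$ fibers which meet each
complex tangent hyperplane only once. We also deduce that the Lempert function
and the Carath\'eodory distance agree on every $\C$-convex domain.
\end{abstract}
\maketitle

We remove the hypotheses of smoothness, strictness and deformability from
Whittlesey's theorem [W1, Theorem 2] that certain polynomial hulls over the
disk are unions of analytic graphs.

Write $\Delta$ for the closed unit disk, $\Gamma$ for its boundary, $A$ for
the disk algebra, and $\widehat K$ for the polynomial hull of a compact set
$K$. The fiber of a set $Y\subset\Delta\times\C^n$ over $z$ is $Y_z$, and
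$\xi\cdot w=\sum\xi_jw_j$. A \emph{selector} for a compact set
$K\subset\Gamma\times\C^n$ is an $f\in(H^\infty)^n$ with $f(z)\in K_z$ almost
everywhere on $\Gamma$. We say that $f$ \emph{clusters in} $K$ if every limit
point over $\Gamma$ of its graph lies in $K$.

A set is \emph{hypoconvex} (or linearly convex) if every point outside it lies
on a complex hyperplane which misses it. An open or compact set $E$ in complex
projective space $\PP^n\supset\C^n$ is \emph{$\C$-convex} if, for every
projective line $\Lambda$, the sets $\Lambda\cap E$ and $\Lambda\setminus E$
are connected and the second is nonempty. Open or compact convex subsets of
$\C^n$ are $\C$-convex, and $\C$-convex sets are hypoconvex. Conversely, if
$n\ge2$, a bounded domain with $C^1$ boundary which misses its complex tangent
hyperplanes is $\C$-convex [H\"o, Corollary 4.6.9].

Let $K\subset\Gamma\times\C^n$ be compact. That $\widehat K\setminus K$ is a
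union of analytic graphs was proved for convex fibers by Alexander and Wermer
[AW] and by S{\l}odkowski [S1]. For $n=1$ and connected, simply connected
fibers it is due to S{\l}odkowski [S2], following Forstneri\v c [F]; see also
[HMa]. Helton and Marshall [HMa] conjectured a hypoconvex version. Whittlesey
proved it in [W1] for $C^6$ families of strictly hypoconvex fibers which
surround an analytic graph and can be deformed to balls. Here ``strictly''
means that the real Hessian of a defining function is positive definite on
complex tangent spaces. In [W2], the strongest result of this kind that we
know, he removed the graph and the deformation for $C^\infty$ families of
strictly hypoconvex fibers. Passing from there to general $\C$-convex fibers
by approximation runs into an open problem of Aizenberg: it is not known
whether even a single $\C$-convex domain can be exhausted by smooth strictly
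hypoconvex ones (see [E], [NZ]).

Our main result (Theorem 2) is that $\widehat K\setminus K$ is a union of
analytic graphs for \emph{every} compact $K$ with $\C$-convex fibers. The
fibers may have wild boundary or empty interior, and they may jump as $z$
varies. This contains the assertion about graphs in each of the theorems
above. An example in \S3 shows that, once smoothness is dropped,
$\C$-convexity cannot be replaced by hypoconvexity, even for star-shaped
fibers.

In Theorem 3 we treat the $H^\infty$ control problem of [HMa], [W1], [W2]. We
characterize the optimal value by duality. We also prove uniqueness and flat
performance using one derivative in $w$, none in $z$, and no condition on
curvature. The smoothness of the solution up to $\Gamma$, obtained in [W1] and
[W2] from their stronger hypotheses, is replaced by membership in VMO.

In Theorem 4 we extend Lempert's theorem on invariant distances [L1], [L2] to
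all $\C$-convex domains. It was known for bounded ones with boundary of class
$C^2$ [J], of class $C^{1,\alpha}$ with $\alpha>1/2$ [E], and slightly beyond
[Gu]. The general case is listed as open in [NZ], as is Znamenskii's question
whether the Kobayashi balls of such a domain are $\C$-convex, which we also
answer. We do not settle Aizenberg's problem.

The proof of Theorem 2 rests on a Hahn--Banach theorem for modules over $A$.
It uses the following three published results. For $E\subset\PP^n$, let $E^*$
be the set of hyperplanes which miss $E$, a subset of the dual projective
space.

\begin{itemize}
\item[(A)] [APS, Theorem 2.3.9] If $E$ is a nonempty open (compact)
$\C$-convex set, then $E^*$ is a nonempty compact (open) $\C$-convex set, and
$E^{**}=E$.

\item[(B)] [\v Sn], [F, Theorem 1] Let $T_z$, $z\in\Gamma$, be a smooth family
of smooth Jordan curves in $\C$, each surrounding a point $p$. Given
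$z_0\in\Gamma$ and $\zeta\in T_{z_0}$, there is exactly one $u\in A$ such that
$u(z_0)=\zeta$, $u(z)\in T_z$ for all $z\in\Gamma$, and $u-p$ has no zeros in
$\Delta$. It is smooth on $\Delta$.

\item[(C)] [We, Lemma 2.2] A Serre microfibration with nonempty weakly
contractible fibers is a Serre fibration. It is therefore a weak homotopy
equivalence, and has a continuous section if the base is a smooth manifold. We
apply this only to the restriction of a locally trivial bundle to an open
subset of its total space, which is always a microfibration.
\end{itemize}

One consequence of (A) will be used repeatedly. Let $E\subset\C^n$ be
nonempty, compact and $\C$-convex, and let $\ell_0,\ell_1$ be affine functions
with $\ell_0$ zero-free on $E$. Then
\begin{equation}\label{image}
(\ell_1/\ell_0)(E)\ \text{ is connected and has connected complement in }\PP^1.
\end{equation}
Indeed, $E$ is connected, since its line sections are. If $\ell_1/\ell_0$ is
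not constant, the map $\zeta\mapsto\{\ell_1-\zeta\ell_0=0\}$ identifies the
complement with a line section of $E^*$.

\section{A contractibility theorem}

In \S\S1--2 we fix a compact set $K\subset\Gamma\times\C^n$ with nonempty
$\C$-convex fibers. Since $\Gamma$ and the fibers are connected, so is $K$.
Fix a point $x_*\in K$.

Let $L$ be the Banach space $C(\Gamma)^{n+1}$, whose elements we regard as
functions affine in $w$:
\[
G(z,w)=g_0(z)+g(z)\cdot w .
\]
Let $L_A=A^{n+1}\subset L$. Its elements are defined on $\Delta\times\C^n$.
Put
\[
S=\{G\in L:\ G|_K=e^h\text{ for some }h\in C(K)\},\qquad S_A=S\cap L_A .
\]
The set $S$ is open in $L$, contains $1$, and is stable under multiplication
by $e^u$ for $u\in C(\Gamma)$. A path in $L$ which starts in $S$ and consists
of functions zero-free on $K$ stays in $S$. By a \emph{module} we mean a
linear subspace $N\subset L$ with $AN\subset N$, and we set
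\[
\Sigma(N)=\{G\in N\cap S:\ G(x_*)=1\}.
\]

\begin{theorem}
For every module $N$, the space $\Sigma(N)$ is empty or weakly contractible.
\end{theorem}

The segment between two elements of $\Sigma(N)$ need not lie in $S$. We shall
join them instead by combinations whose coefficients are analytic in $z$.
Finding the coefficients is a scalar Riemann--Hilbert problem of the kind used
in [F] and [S2]. We state its solution here and derive it from (B) in \S6.

\begin{lemma}\label{RH}
Let $P$ be a sphere of dimension $k\ge0$, and let
$X\subset P\times\Gamma\times\C$ be compact. Suppose that each fiber $X_{s,z}$
is nonempty and connected, and that $\PP^1\setminus\exp X_{s,z}$ is connected.
Then there are $R>0$ and a continuous map $(s,t)\mapsto u_{s,t}$ from
$P\times\R$ to $A$ such that
\[
\exp u_{s,t}(z)\notin\exp X_{s,z}\qquad(s\in P,\ t\in\R,\ z\in\Gamma),
\]
and $u_{s,t}$ is the constant $t$ when $|t|\ge R$.
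\end{lemma}

\begin{proof}[Proof of Theorem 1]
Fix $G^0\in\Sigma(N)$, and let $s\mapsto G_s$ be a continuous map of a sphere
$P$ into $\Sigma(N)$. Each $G\in\Sigma(N)$ has a unique continuous logarithm
on $K$ vanishing at $x_*$, and it depends continuously on $G$. Let $X$ be the
image of $P\times K$ under
\[
(s,z,w)\longmapsto\bigl(s,\ z,\ \log G_s(z,w)-\log G^0(z,w)+\pi i\bigr).
\]
Then $\exp X_{s,z}$ is the image of $K_z$ under $-G_s/G^0$, so by
\eqref{image} we may apply Lemma \ref{RH}. The functions
\[
H_{s,t}=G_s+e^{u_{s,t}}G^0
\]
belong to $N$ and have no zeros on $K$. The quotient $H_{s,t}/H_{s,t}(x_*)$
tends to $G_s$ as $t\to-\infty$ and to $G^0$ as $t\to+\infty$, uniformly in
$s$. It therefore stays in $S$, and it is a homotopy in $\Sigma(N)$ from the
given map to a constant.
\end{proof}

\section{Extension of modules disjoint from $S$}

The geometric Hahn--Banach theorem is proved by enlarging a subspace which
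misses an open convex set, one dimension at a time. We do the same with
modules which miss $S$. The enlarging step is modeled on the classical proof
that $\C$-convex sets are hypoconvex (see [APS], [H\"o]), in which the
topology of the pencil $\PP^1$ forces some line to miss the set.

\begin{lemma}\label{pencil}
Let $|a|<1$, and let $M\subset N$ be closed modules such that
\[
(z-a)N\subset M,\qquad \dim N/M=2,\qquad M\cap S=\emptyset .
\]
For a line $l\in\PP(N/M)$, let $N_l$ be its preimage in $N$. Then each $N_l$
is a module, and
\[
U=\{l:\ N_l\cap S\ne\emptyset\}
\]
is either empty or a simply connected domain different from the whole sphere
$\PP(N/M)$.
\end{lemma}

\begin{proof}
For $\varphi\in A$ and $G\in N$ we have
$\varphi G-\varphi(a)G\in(z-a)N\subset M$. Hence every linear space between
$M$ and $N$ is a module.

Since $N\cong M\oplus\C^2$, the projection
$(N\setminus M)/\C^*\to\PP(N/M)$ is a locally trivial bundle with fiber $M$.
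The map $G\mapsto G/G(x_*)$ identifies the open subset $(N\cap S)/\C^*$ of its
total space with $\Sigma(N)$. Thus $U$ is open, and $\Sigma(N)\to U$ is a
microfibration whose fiber over $l$ is $\Sigma(N_l)$. If $U\neq\emptyset$,
then Theorem 1 shows that the fibers and the total space are weakly
contractible. By (C), so is $U$. The sphere is not.
\end{proof}

\begin{lemma}\label{HB}
Let $|a|<1$, and let $M_0$ be a module with
$(z-a)L_A\subset M_0\subset L_A$ and $M_0\cap S=\emptyset$. Then there is an
analytic map $f:\op\to\C^n$ such that
\[
G(a,f(a))=0\quad(G\in M_0),\qquad G(b,f(b))\ne0\quad(G\in S_A,\ |b|<1).
\]
\end{lemma}

\begin{proof}
By Zorn's lemma there is a module $M\supset M_0$ which is maximal among the
modules in $L$ disjoint from $S$. It is closed, because $S$ is open. Put
$N=(z-a)^{-1}M$. This is a closed module which contains $M$ and $L_A$, and
every linear space between $M$ and $N$ is a module. If $\dim N/M\ge2$, apply
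Lemma \ref{pencil} to an intermediate space $N'$ with $\dim N'/M=2$. It gives
a module larger than $M$ and disjoint from $S$, which is impossible. Since
$1\in N\setminus M$, we conclude that
\begin{equation}\label{codim}
N=(z-a)N\oplus\C\cdot1 .
\end{equation}

Let $|b|<1$. On $\Gamma$ the function
$(z-a)/(z-b)=(1-a\bar z)/(1-b\bar z)$ has a continuous logarithm.
Multiplication by it carries $(z-b)N$ onto $M$ and preserves $S$. Hence
\begin{equation}\label{miss}
(z-b)N\cap S=\emptyset .
\end{equation}
Consider the operators
\[
T_b:N\oplus\C\to N,\qquad T_b(G,\lambda)=(z-b)G+\lambda .
\]
Multiplication by $z-b$ is bounded below on $N$, and $1\notin(z-b)N$ by
\eqref{miss}. So $T_b$ is injective with closed range, that is, bounded below.
An operator which is bounded below and is a norm limit of invertible operators
is invertible. Thus the set of $b\in\op$ for which $T_b$ is invertible is both
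open and closed. By \eqref{codim} it contains $a$, so it is all of $\op$.

Let $\lambda_b(G)$ be the second component of $T_b^{-1}G$. It is analytic in
$b$, and $\lambda_b$ is the linear functional on $N$ with kernel $(z-b)N$ and
$\lambda_b(1)=1$. Define $f_j(b)=\lambda_b(w_j)$. For $G\in L_A$ we have
$G-G(b,\cdot)\in(z-b)L_A$, so
\[
\lambda_b(G)=G(b,f(b)).
\]
The two assertions now follow from $M_0\subset(z-a)N$ and from \eqref{miss}.
\end{proof}

The next two lemmas compare the zero sets of elements of $S_A$ with
$\widehat K$. The first is Oka's sweeping argument, which is also used in
[W1].

\begin{lemma}\label{sweep}
No element of $S_A$ has a zero on $\widehat K$.
\end{lemma}

\begin{proof}
By Theorem 1, the set $S_A=\C^*\cdot\Sigma(L_A)$ is connected. Those of its
elements which are zero-free on $\widehat K$ form an open subset containing
$1$. Such an element $G$ is invertible in the uniform closure of the
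polynomials on $K$, whose spectrum is $\widehat K$. Therefore
$\min_{\widehat K}|G|=\min_K|G|$. It follows that the subset is also closed in
$S_A$.
\end{proof}

\begin{lemma}\label{peak}
If $z_0\in\Gamma$ and $w_0\notin K_{z_0}$, then $G(z_0,w_0)=0$ for some
$G\in S_A$.
\end{lemma}

\begin{proof}
Let $V$ be the set of affine functions on $\C^n$ which are zero-free on
$K_{z_0}$. By (A), it is a connected open set, and it contains an $\ell$ with
$\ell(w_0)=0$. Choose a polynomial map $\beta$ from $\C$ to the affine
functions with $\beta(0)=1$, $\beta(1)=\ell$ and $\beta([0,1])\subset V$. By
compactness there are a convex neighborhood $W$ of $[0,1]$ in $\C$, an open
arc $I\ni z_0$, and $\epsilon>0$ such that $\beta(\zeta)$ is zero-free on
$K_z$ in each of two cases: when $\zeta\in W$ and $z\in I$, and when
$|\zeta|\le\epsilon$ and $z\in\Gamma$. Put
\[
\varphi(z)=1-\Bigl(1-\Bigl(\frac{1+\bar z_0z}{2}\Bigr)^m\Bigr)^{\delta}\in A .
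\]
The $\delta$th power has modulus at most $2^\delta$ and argument at most
$\delta\pi/2$ in absolute value. So for small $\delta>0$ we have
$\varphi(\Delta)\subset W$ for all $m$. Then take $m$ so large that
$|\varphi|\le\epsilon$ on $\Gamma\setminus I$. The elements
$\beta(r\varphi)$ of $L_A$, $0\le r\le1$, are zero-free on $K$ and join $1$ to
$G=\beta(\varphi)$. Hence $G\in S_A$. Since $\varphi(z_0)=1$, we have
$G(z_0,w_0)=0$.
\end{proof}

\section{Polynomial hulls with $\C$-convex fibers}

\begin{theorem}
Let $n\ge1$, and let $K\subset\Gamma\times\C^n$ be a compact set with nonempty
$\C$-convex fibers.
\begin{itemize}
\item[(a)] The set $\widehat K\setminus K$ is the union of the graphs over
$\op$ of the selectors for $K$. Every selector clusters in $K$.
\item[(b)] A point of $\Delta\times\C^n$ lies outside $\widehat K$ if and only
if it is a zero of a function $G=g_0(z)+g(z)\cdot w$ which has coefficients in
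$A$ and a continuous logarithm on $K$.
\item[(c)] We have $\widehat K=K$ if and only if $zG$ has a continuous
logarithm on $K$ for some $G\in L_A$. Otherwise $\widehat K_a$ is nonempty and
$\C$-convex for every $a\in\Delta$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $Z$ be the set of points of $\Delta\times\C^n$ at which no element of
$S_A$ vanishes. It is bounded, since $w_j-c\in S_A$ when $|c|>\max_K|w_j|$. It
is closed, for if $G\in S_A$ vanishes at $x$, then $G-G(x')\in S_A$ for all
$x'$ near $x$. By Lemmas \ref{sweep} and \ref{peak},
\[
\widehat K\subset Z,\qquad Z\cap(\Gamma\times\C^n)=K .
\]
If the graph of an analytic map $f:\op\to\C^n$ lies in $Z$, then $f$ is
therefore bounded and clusters in $K$, so it is a selector. Conversely, by the
maximum principle the graph of a selector lies in $\widehat K$, and so in $Z$.

Let $(a,p)\in Z$ with $|a|<1$. Lemma \ref{HB} applies to
$M_0=\{G\in L_A:G(a,p)=0\}$. It gives an $f$ whose graph lies in $Z$, and
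$f(a)=p$ because $w_j-p_j\in M_0$. Thus $Z=\widehat K$, and (a) and (b) are
proved.

If $zG\in S$ for some $G\in L_A$, then $\widehat K_0=\emptyset$ by (b). In
that case there are no selectors, and $\widehat K=K$ by (a). If there is no
such $G$, then Lemma \ref{HB} with $a=0$ and $M_0=zL_A$ produces a selector.

Suppose finally that there is a selector, and let $|a|<1$. By (b), no
$G\in S_A$ vanishes identically on $\{a\}\times\C^n$. So we may form the set
\[
U_a=\{[G(a,\cdot)]:\ G\in S_A\}
\]
in the dual projective space. It is open, because $S_A$ is open in $L_A$.
Given a two-dimensional space $W$ of affine functions, apply Lemma
\ref{pencil} to $M=(z-a)L_A$ and $N=\{G\in L_A:G(a,\cdot)\in W\}$. We find
that $U_a\cap\PP(W)$ is empty or a simply connected proper subdomain of
$\PP(W)$. Hence $U_a$ is $\C$-convex. It contains the hyperplane at infinity
$[1]$, so $U_a^*\subset\C^n$, and $U_a^*=\widehat K_a$ by (b). By (A),
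$\widehat K_a$ is $\C$-convex.
\end{proof}

Empty fibers cause no difficulty. If there is one, the projection of $K$ is a
polynomially convex subset of $\Gamma$. The nonempty fibers $K_z$ are
polynomially convex, by Theorem 2 applied to $\Gamma\times K_z$. Hence
$\widehat K=K$.

Theorem 2 has a dual form. For an open set $\Omega\subset\Gamma\times\C^n$,
for $|a|<1$ and for $\xi\in\C^n$, put
\begin{gather*}
\Sel(\Omega)=\{f\in A^n:\ f(z)\in\Omega_z\text{ for all }z\in\Gamma\},\qquad
\Omega_a=\{f(a):\ f\in\Sel(\Omega)\},\\
H_\xi=\{w:\ 1+\xi\cdot w=0\},\qquad
\Omega'=\{(z,\xi)\in\Gamma\times\C^n:\ H_\xi\cap\Omega_z=\emptyset\}.
\end{gather*}
We first record a fact about logarithms.

\begin{lemma}\label{log}
Let $B$ be a compact metric space, and let $Y\subset B\times\C^n$ be a compact
set whose fibers are $\C$-convex and contain $0$. Let $h\in C(Y)$ be zero-free
and affine on each fiber. If $h(\cdot,0)$ has a continuous logarithm on $B$,
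then $h$ has one on $Y$. This logarithm is a uniform limit of finite sums
$\sum\chi_j(b)Q_j(w)$, with $\chi_j\in C(B)$ and $Q_j$ polynomials.
\end{lemma}

\begin{proof}
By \eqref{image}, the set $h(b,Y_b)$ is connected and does not separate $0$
from $\infty$. So there is a branch of the logarithm near it which takes the
prescribed value at $h(b,0)$. Since $Y$ is compact, the same branch serves for
all $b'$ near $b$. This gives continuity. The approximation follows from
Runge's theorem on each fiber and a partition of unity on $B$.
\end{proof}

\begin{corollary}
Let $\Omega\subset\Gamma\times\C^n$ be an open set, possibly unbounded, whose
fibers are $\C$-convex and contain $0$. Let $|a|<1$. Then $\Omega'$ is compact
with $\C$-convex fibers, and $\Omega_a$ is a $\C$-convex domain. If $H_\xi$
misses $\Omega_a$, there is a $g\in(H^\infty)^n$ which clusters in $\Omega'$,
such that $g(a)=\xi$ and $1+g\cdot f$ is zero-free in $\op$ for every
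$f\in\Sel(\Omega)$.
\end{corollary}

\begin{proof}
Since $\Omega$ is an open neighborhood of $\Gamma\times\{0\}$, the set
$\Omega'$ is closed and bounded. Its fiber over $z$ is $(\Omega_z)^*$, with
$\xi=0$ standing for the hyperplane at infinity. By (A) we may take
$K=\Omega'$ in Theorem 2. Again by (A), the affine functions of $\xi$ which
are zero-free on $\Omega'_z$ are the nonzero multiples of the functions
$1+w\cdot\xi$ with $w\in\Omega_z$. Lemma \ref{log} now gives
\[
S_A=\{g_0(z)(1+f(z)\cdot\xi):\ g_0\text{ invertible in }A,\ f\in\Sel(\Omega)\}.
\]
The zero function is a selector for $\Omega'$, and the open $\C$-convex set
$U_a$ in the proof of Theorem 2 is $\Omega_a$. If $H_\xi$ misses $\Omega_a$,
then $(a,\xi)$ lies in the hull of $\Omega'$ by Theorem 2(b). Let $g$ be a
selector through this point, and use (a) and (b).
\end{proof}

Sets with contractible fibers whose hulls contain no graphs were found by
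Helton and Merino [HMe] and by \v Cerne [\v Ce]. The familiar obstruction,
that $z$ has no analytic square root, also works for hypoconvex fibers.

\begin{example}
Let $V=\{\zeta\in\C:\Im\zeta+|\Re\zeta|\ge1\}$, and put
\begin{gather*}
E=\{w\in\C^2:\ |w_1|\le1,\ |w_2|\le3,\ |\Im w_1|\le\Re w_2,\
w_1+iw_2\in V,\ -w_1+iw_2\in V\},\\
K=\{(\zeta^2,\ \zeta w_1,\ \zeta^{-2}w_2):\ \zeta\in\Gamma,\ w\in E\}.
\end{gather*}
Since $E$ is invariant under $w_1\mapsto-w_1$, each fiber of $K$ is a unitary
image of $E$. The set $V$ is a union of two closed half-planes, each with $2i$
in its interior. Thus $E$ is the intersection of a convex body with two linear
preimages of a star-shaped compact plane set. It is therefore hypoconvex and
polynomially convex. It is also star-shaped about the interior point $(0,2)$,
with continuous Minkowski functional, so it is homeomorphic to a closed ball.

The hull of $K$ contains the disk $\{(\zeta^2,\zeta,0):|\zeta|\le1\}$, because
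$E\cap\{w_2=0\}=\{(\pm1,0)\}$. But $K$ has no selector $f$. For
$\Re(zf_2)$ would be nonnegative on $\Gamma$ with mean zero. This forces
$f_2=0$, and then $f_1^2=z$.
\end{example}

\section{The $H^\infty$ control problem}

Let $\rho:\Gamma\times\C^n\to\R$ be continuous, with compact sublevel sets
$K^t=\{\rho\le t\}$. The problem is to find
\begin{equation}\label{control}
\gamma_\rho=\inf_{f\in(H^\infty)^n}\ \operatorname*{ess\,sup}_{z\in\Gamma}\
\rho(z,f(z))
\end{equation}
and the functions which attain it. Write
$D_w\rho=(\partial\rho/\partial w_1,\dots,\partial\rho/\partial w_n)$. For
uniqueness we shall impose the following conditions at a single level $t$:
\begin{equation}\label{reg}
\left[\ \parbox{0.8\textwidth}{
(a) $n\ge2$, and the fibers of $K^t$ are nonempty and connected;

\smallskip
(b) $D_w\rho$ exists, is continuous and is nonzero near $\{\rho=t\}$;

\smallskip
(c) if $\rho(z,w)=t$, the complex tangent hyperplane
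$\{v:D_w\rho(z,w)\cdot(v-w)=0\}$ meets $K^t_z$ only at $w$.}\right.
\end{equation}
They hold for the smooth strictly hypoconvex sets of [W1] and [W2]; see the
introduction of [W1].

Assume \eqref{reg}, and write $K=K^t$ and $\Omega=\{\rho<t\}$. Each $\Omega_z$
is a bounded $C^1$ domain which misses its complex tangent hyperplanes, so it
is $\C$-convex. A complex line which meets $\Omega_z$ is transverse to
$\partial\Omega_z$, so it meets $K_z$ in a closed Jordan domain. Any other
line which meets $K_z$ lies in a tangent hyperplane, so it meets $K_z$ in one
point. Thus $K_z$ is $\C$-convex too.

We shall use Sarason's theorems (see [Gar, Chapters VI and IX]) that
$H^\infty+C(\Gamma)$ is a closed algebra, and that
$QC=L^\infty\cap\mathrm{VMO}$ is a $C^*$-subalgebra of it. A bounded $h$ is in
VMO if and only if $\int|h-h(a)|^2\,dP_a\to0$ as $|a|\to1$, where $P_a$ is
harmonic measure and $h(a)=\int h\,dP_a$.

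\begin{lemma}\label{vmo}
Let $Y\subset\Gamma\times\C^n$ be compact with $\C$-convex fibers, and let
$h\in(H^\infty)^n$ cluster in $Y$. Suppose that for each limit point $(z,v)$
over $\Gamma$ of the graph of $h$ there is an affine function $\ell$ whose
only zero on $Y_z$ is $v$, and such that $0$ is a boundary point of
$\ell(Y_z)$. Then $h\in\mathrm{VMO}$.
\end{lemma}

\begin{proof}
Let $(a_k,h(a_k))\to(z,v)$ with $z\in\Gamma$, and let $\mu$ be a weak limit
point of the measures $h_*P_{a_k}$. Then $\mu$ is a probability measure on
$Y_z$ which represents $v$ for polynomials, and $\ell_*\mu$ represents $0$. By
\eqref{image}, the set $\ell(Y_z)$ has connected complement. Each of its
boundary points is therefore a peak point for the uniform closure of the
polynomials [Gam]. Hence $\ell_*\mu$ is the point mass at $0$, and $\mu$ is
the point mass at $v$. It follows that $\int|h-h(a_k)|^2\,dP_{a_k}\to0$.
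\end{proof}

The next proof follows the plan of [W1, Lemma 4]: we show that a selector must
lie in an analytic family of tangent hyperplanes.

\begin{lemma}\label{unique}
Assume \eqref{reg}, with $K=K^t$ and $\Omega=\{\rho<t\}$.
\begin{itemize}
\item[(i)] If $\Sel(\Omega)\ne\emptyset$, $|a|<1$ and $p\notin\Omega_a$, then
at most one selector $f$ for $K$ has $f(a)=p$.
\item[(ii)] If $\Sel(\Omega)=\emptyset$, then $K$ has at most one selector
$f$.
\end{itemize}
In both cases such an $f$ clusters in $\{\rho=t\}$ and belongs to
$\mathrm{VMO}$.
\end{lemma}

\begin{proof}
(i) After subtracting an element of $\Sel(\Omega)$ from $w$, we may assume
that $0\in\Omega_z$ for all $z$. Let $B\subset\Omega'$ be the set of $(z,\xi)$
for which $H_\xi$ is a complex tangent hyperplane of $K_z$. The map
$(z,w)\mapsto(z,-D_w\rho/(D_w\rho\cdot w))$ is a continuous bijection of
$\{\rho=t\}$ onto $B$. So $B$ is compact, and the point of tangency
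$\omega(z,\xi)$ is continuous on $B$. Put
\[
\nu(z,\xi)=\overline{D_w\rho(z,\omega(z,\xi))},\qquad
\sigma(z,\xi)=-\xi\cdot\nu(z,\xi)\ne0 .
\]
We claim that for some $\epsilon>0$,
\begin{equation}\label{sector}
1+\xi\cdot w+s\,\sigma(z,\xi)\ne0\quad\text{if }(z,\xi)\in B,\ w\in K_z,\
0<|s|\le\epsilon,\ |\arg s|\le\pi/4 .
\end{equation}
Otherwise there are convergent sequences $(z_k,\xi_k,w_k)\to(z,\xi,w)$ and
$s_k\to0$ as in \eqref{sector} with $w_k-s_k\nu_k\in H_{\xi_k}$, where
$\nu_k=\nu(z_k,\xi_k)$. Then $w\in H_\xi\cap K_z$, so $w=\omega(z,\xi)$. For
large $k$,
\[
\rho(z_k,w_k-s_k\nu_k)=\rho(z_k,w_k)-2|\nu(z,\xi)|^2\Re s_k+o(|s_k|)<t .
\]
This is impossible, since $H_{\xi_k}$ misses $\Omega_{z_k}$. The claim is
proved, and we may assume also that $\epsilon|\sigma|<1$ on $B$.

Next we construct the family of hyperplanes. The hyperplanes through $p$ form
a connected space. Those which meet $\Omega_a$ form an open subset, which is
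nonempty because $n\ge2$, and proper by the Corollary and (A). Take a boundary
point $H_{\xi_0}$ of this subset. It misses $\Omega_a$. Since $\Omega_a$ is
bounded, it contains a point $p'\in\overline{\Omega_a}$. Let $g$ be given by
the Corollary, with $g(a)=\xi_0$. Choose $f_k\in\Sel(\Omega)$ with
$f_k(a)\to p'$, converging locally uniformly to some $f_*$. The graph of $f_*$
lies in $\widehat K$, so $f_*$ clusters in $K$. The functions $1+g\cdot f_k$
are zero-free and their limit vanishes at $a$. By Hurwitz' theorem,
$1+g\cdot f_*\equiv0$. Consequently, if $(z,\xi)$ is a limit point over
$\Gamma$ of the graph of $g$, then $H_\xi$ misses $\Omega_z$ and meets $K_z$.
That is, $g$ clusters in $B$.

For $(z,\xi)\in B$, put $\omega=\omega(z,\xi)$ and
$\ell(\xi')=1+\xi'\cdot\omega$. The only hyperplane through $\omega$ which
misses $\Omega_z$ is $H_\xi$, so $\xi$ is the only zero of $\ell$ on
$\Omega'_z$. The line $\C\omega$ is transverse to $\partial\Omega_z$. So there
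are arbitrarily small $\zeta$ with $\omega/(1-\zeta)\in\Omega_z$, and these
$\zeta$ lie outside $\ell(\Omega'_z)$. Lemma \ref{vmo} shows that
$g\in\mathrm{VMO}$. Hence $\chi(z,g(z))\in QC$ for every $\chi\in C(B)$.

Now let $f$ be a selector with $f(a)=p$. Put
$\varphi=1+g\cdot f\in H^\infty$, so that $\varphi(a)=0$. By \eqref{sector},
Lemma \ref{log} applies to the function $1+\xi\cdot w+\epsilon\sigma$ on
$\{(z,\xi,w):(z,\xi)\in B,\ w\in K_z\}$. Substituting $\xi=g(z)$ and $w=f(z)$,
we obtain
\[
\varphi+\epsilon\,\sigma(z,g)=e^h\ \text{ a.e.\ on }\Gamma,\qquad
h\in H^\infty+C(\Gamma).
\]
Suppose that at some point $\varphi e^{-h}=-\tau$, with $\tau\ne0$ and
$|\arg\tau|\le\pi/4$. Then $\varphi+s\sigma=0$ there, with
$s=\epsilon/(1+1/\tau)$. By \eqref{sector}, this happens almost nowhere.
Choose $h_1\in H^\infty$ with $|\Im(h-h_1)|\le\pi/8$, by approximating the
imaginary part of the continuous summand of $h$ by that of a polynomial. The
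boundary values of $\varphi e^{-h_1}$ omit the open sector
$|\arg(-\zeta)|<\pi/8$. A closed disk about $0$ with this sector removed is
polynomially convex, so $\varphi e^{-h_1}$ omits the sector in $\op$ as well.
It vanishes at $a$, so $\varphi\equiv0$ by the open mapping theorem.

By \eqref{reg}(c), it follows that $f(z)=\omega(z,g(z))$ almost everywhere.
This proves uniqueness. In the same way, each limit point over $\Gamma$ of the
graph of $f$ has the form $(z,\omega(z,\xi))$, so $f$ clusters in
$\{\rho=t\}$. Finally, Lemma \ref{vmo} applies to $f$ with $Y=K$ and
$\ell(w)=1+\xi\cdot w$, because $0\in\partial\,\ell(K_z)$ by \eqref{sector}.

(ii) Write $z^m\Omega=\{(z,z^mw):(z,w)\in\Omega\}$. The open set $\Omega$ has
nonempty connected fibers, so constant local sections can be joined into a
continuous section over $\Gamma$. Approximating it by a trigonometric
polynomial, we see that $\Sel(z^m\Omega)\ne\emptyset$ for some $m\ge1$. As in
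[W1, \S4], take the least such $m$. Then no element of $\Sel(z^m\Omega)$
vanishes at $0$. The function $\rho(z,z^{-m}w)$ satisfies \eqref{reg}, and we
apply (i) to $z^mf$, with $a=0$ and $p=0$.
\end{proof}

A point $(a,p)$ with $p\in\Omega_a$ is interior to $\widehat K$. So under
\eqref{reg}, exactly one selector passes through each boundary point of
$\widehat K$ over $\op$. This extends the uniqueness assertion of
[W1, Theorem 2] and [W2, Theorem 1].

\begin{theorem}
Let $\rho:\Gamma\times\C^n\to\R$ be continuous, with compact sublevel sets.
\begin{itemize}
\item[(a)] Suppose that $K^t$ has nonempty $\C$-convex fibers. Then
$t<\gamma_\rho$ if and only if $zG$ has a continuous logarithm on $K^t$ for
some $G\in L_A$.
\item[(b)] If $K^{\gamma_\rho}$ has $\C$-convex fibers, then the infimum
\eqref{control} is attained, and it equals the infimum over $A^n$.
\item[(c)] If \eqref{reg} holds for $t=\gamma_\rho$, then exactly one $f$
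attains the infimum. It belongs to $\mathrm{VMO}$ and clusters in
$\{\rho=\gamma_\rho\}$. In particular, $\rho(z,f(z))=\gamma_\rho$ almost
everywhere on $\Gamma$.
\end{itemize}
\end{theorem}

The existence statement in (b) goes back to [HMa], and is included for
completeness.

\begin{proof}
Let $t\ge\gamma_\rho$. Each $K^s$ with $s>t$ has a selector. By compactness,
$K^t$ has nonempty fibers, and $\widehat{K^t}=\bigcap_{s>t}\widehat{K^s}$ has
a point over $0$. If the fibers of $K^t$ are $\C$-convex, Theorem 2 gives a
selector for $K^t$. On the other hand, $K^t$ has no selector when
$t<\gamma_\rho$. Now (a) follows from Theorem 2(a) and (c).

With $t=\gamma_\rho$ we obtain a minimizer $f$. It clusters in
$K^{\gamma_\rho}$, so
\[
\limsup_{r\uparrow1}\ \max_{z\in\Gamma}\rho(z,f(rz))\le\gamma_\rho .
\]
This proves (b). By the definition of $\gamma_\rho$, the set
$\Sel(\{\rho<\gamma_\rho\})$ is empty, so (c) follows from Lemma
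\ref{unique}(ii).
\end{proof}

\section{Invariant distances of $\C$-convex domains}

Let $D\subset\C^n$ be a domain, let $p,q\in D$, and let $v\in\C^n$. With
$h:\op\to D$ and $F:D\to\op$ ranging over analytic maps such that $h(0)=p$ and
$F(p)=0$, put
\begin{align*}
l_D(p,q)&=\inf\{|a|:\ h(a)=q\},& c_D(p,q)&=\sup|F(q)|,\\
\kappa_D(p;v)&=\inf\{|\lambda|:\ \lambda h'(0)=v\},& C_D(p;v)&=\sup|dF_p(v)|.
\end{align*}
The first two are the hyperbolic tangents of the Lempert function and the
Carath\'eodory pseudodistance. The last two are the Kobayashi--Royden and
Carath\'eodory--Reiffen pseudometrics. By the Schwarz lemma, $c_D\le l_D$ and
$C_D\le\kappa_D$. The hyperbolic tangent of the Kobayashi pseudodistance lies
between $c_D$ and $l_D$.

\begin{theorem}
For every $\C$-convex domain $D\subset\C^n$ we have $l_D=c_D$ and
$\kappa_D=C_D$. All Kobayashi balls of $D$ are $\C$-convex.
\end{theorem}

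\begin{proof}
Take $p=0$, and apply the Corollary to the open set $\Omega$ with fibers
$\Omega_z=\bar zD$.

Let $f\in\Sel(\Omega)$ and $h=zf$, so that $h(\Gamma)\subset D$. We claim that
$h(\Delta)\subset D$. For $\xi$ in the connected set
$D^*=\{\xi:H_\xi\cap D=\emptyset\}$, the function $1+\xi\cdot h$ is zero-free
on $\Gamma$. Its winding number is the same as for $\xi=0$, so it is zero-free
on $\Delta$. The claim follows from $D^{**}=D$. We deduce that for $0<r<1$,
\begin{equation}\label{balls}
r\Omega_r=\{q\in D:\ l_D(0,q)<r\},\qquad
\Omega_0\subset\{v:\ \kappa_D(0;v)\le1\}.
\end{equation}
The second relation holds because $h'(0)=f(0)$. For the first, we may replace
$f$ by a nearby polynomial with the same value at $r$. Then $h$ maps a disk of
radius greater than $1$ into $D$, so $l_D(0,rf(r))<r$. Conversely, suppose
that $h:\op\to D$ has $h(0)=0$ and $h(a)=q$ with $|a|<r$. Then $h(az/r)/z$
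belongs to $\Sel(\Omega)$ and has the value $q/r$ at $r$.

Now let $g\in(H^\infty)^n$ cluster in $\Omega'$. Following Lempert's
construction of left inverses [L2], consider the equation
\begin{equation}\label{inverse}
z+g(z)\cdot w=0\qquad(|z|<1,\ w\in D).
\end{equation}
For $(z,\xi)\in\Omega'$ and $w\in D$ we have
$z+\xi\cdot w=z(1+\xi\cdot\bar zw)\ne0$. So as $w$ ranges over a compact
subset of $D$, the roots of \eqref{inverse} stay in a compact subset of $\op$.
Their number, with multiplicity, is thus locally constant in $w$, and it is
$1$ for $w=0$. The root is an analytic function $F:D\to\op$, with $F(0)=0$ and
$dF_0(v)=-g(0)\cdot v$.

Suppose that $l_D(0,q)\ge r$, where $0<r<1$. By \eqref{balls},
$q/r\notin\Omega_r$. By the Corollary and (A), some hyperplane $H_\xi$ through
$q/r$ misses $\Omega_r$, and there is a $g$ as above with $g(r)=\xi$. Then
$F(q)=r$, so $c_D(0,q)\ge r$. Hence $c_D=l_D$.

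Likewise, if $\kappa_D(0;v)>1$, then $v\notin\Omega_0$, and there is a $g$ as
above with $1+g(0)\cdot v=0$. Then $dF_0(v)=1$, so $C_D(0;v)\ge1$. By
homogeneity, $C_D=\kappa_D$. Finally, the Kobayashi balls about $0$ are the
sets $r\Omega_r$, which are $\C$-convex by the Corollary.
\end{proof}

\section{Appendix}

It remains to prove Lemma \ref{RH}. Write $B=P\times\Gamma$ and $b=(s,z)$. We
construct curves which run from left to right across the plane and avoid
$X_b+2\pi i\mathbf Z$. The functions $u_{s,t}$ will take their boundary values
on these curves.

\medskip
\emph{Step 1: arcs from $0$ to $\infty$.} Let $\mathcal E$ be the space of
$C^1$ embeddings $\alpha:[0,1]\to\PP^1$ with $\alpha(0)=0$ and
$\alpha(1)=\infty$, in the $C^1$ topology. The pairs $(b,\alpha)$ for which
$\alpha$ avoids $\exp X_b$ form an open subset of $B\times\mathcal E$. We
claim that its fibers over $B$ are contractible. The domain
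$\PP^1\setminus\exp X_b$ is simply connected, so there is a diffeomorphism of
it onto $\C$ taking $0,\infty$ to $0,1$. The space of $C^1$ embedded arcs from
$0$ to $1$ in $\C$ is contracted by
\[
\alpha_r(y)=\frac{\alpha(ry)}{\alpha(r)}\quad(0<r\le1),\qquad\alpha_0(y)=y .
\]
This is continuous in $(r,\alpha)$, since
$\alpha_r'(y)=\alpha'(ry)/\int_0^1\alpha'(rv)\,dv$. By (C), there is a
continuous family $\alpha_b\in\mathcal E$ such that $\alpha_b$ avoids
$\exp X_b$.

\medskip
\emph{Step 2: logarithms of the arcs.} The function
$q_b(y)=\alpha_b(y)(1-y)/y$ extends to a continuous map
$B\times[0,1]\to\C^*$. Put $y(x)=e^x/(1+e^x)$ for $x\in\R$. The continuous
logarithms of $\alpha_b(y(x))$ are the curves
\[
x\longmapsto x+\log q_b(y(x))+2\pi ik,\qquad k\in\mathbf Z .
\]
They are disjoint properly embedded lines, and they cut the plane into strips.
The connected set $X_b$ misses them, so it lies in one strip. Write the lower
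edge of that strip as $x+\eta_b(x)$. Locally in $b$ we may choose $\log q_b$
continuously, and then the index $k$ of this edge is locally constant, because
$X$ is compact. Hence $\eta$ is continuous and bounded on $B\times\R$. Its
derivative in $x$ is continuous too, and
\[
1+\eta_b'(x)=y(1-y)\,\alpha_b'(y)/\alpha_b(y)\longrightarrow1
\qquad(x\to\pm\infty),
\]
uniformly in $b$.

\medskip
\emph{Step 3: straightening the ends.} Let $C>0$ bound $|\eta|$, and also
$|\Re\zeta|$ for $(b,\zeta)\in X$. Choose $R_0>0$ with $|\eta_b'(x)|\le1/4$
for $|x|\ge R_0$. Let $\chi:\R\to[0,1]$ be smooth with compact support, with
$\chi(x)=1$ for $|x|\le R_0+3C$ and $|\chi'|\le1/(4C)$. Put
\[
c_b(x)=x+\chi(x)\eta_b(x).
\]
Then $\Re c_b'\ge1/2$ for $|x|\ge R_0$, so $c_b$ is an immersion. If
$c_b(x)=c_b(x')$ with $x\ne x'$, then $|x-x'|\le2C$, and one of $|x|,|x'|$
exceeds $R_0+3C$. Both points then lie in a half-line on which $\Re c_b$ is
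strictly increasing, a contradiction. So $c_b$ is an embedding. It avoids
$X_b+2\pi i\mathbf Z$, since $|\Re c_b|>C$ wherever $\chi\ne1$.

Both properties survive perturbations which are uniformly small together with
their derivatives in $x$. We mollify $\chi\eta$ in $x$ and use a partition of
unity in $b$. We may thus assume that $c$ is smooth on $B\times\R$, and that
$c_b(x)-x$ has compact support.

\medskip
\emph{Step 4: the boundary value problem.} Choose $R$ so large that, for all
$b$, we have $c_b(x)=x$ for $|x|\ge R-1$ and $|c_b(x)|<R$ for $|x|<R$. Let $J$
be a smooth Jordan curve which meets the disk $|\zeta|\le2R$ exactly in
$[-2R,2R]$ and surrounds $p=3iR/2$. Then
\[
T_b=(J\setminus[-R,R])\cup c_b([-R,R])
\]
is a smooth family of Jordan curves surrounding $p$. For $|t|\le R$, let
$u_{s,t}$ be the function given by (B) for the curves $T_{s,z}$, with
$u_{s,t}(1)=c_{s,1}(t)$. The constants $\pm R$ solve the same boundary
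problem. By the uniqueness in (B), we have $u_{s,\pm R}=\pm R$, and for
$|t|<R$ the function $u_{s,t}$ omits $\pm R$ on $\Gamma$. Hence
\[
u_{s,t}(z)=c_{s,z}(x_{s,t}(z))\qquad(z\in\Gamma)
\]
for a smooth function $x_{s,t}:\Gamma\to[-R,R]$. For $|t|>R$ put $u_{s,t}=t$.
In all cases $u_{s,t}(z)\in c_{s,z}(\R)$, so
$\exp u_{s,t}(z)\notin\exp X_{s,z}$.

\medskip
\emph{Step 5: continuity in $(s,t)$.} Let $\Pi_-$ be the projection onto
negative Fourier modes, which is bounded on the H\"older space
$C^{1/2}(\Gamma)$. Consider the $C^1$ map
\[
P\times C^{1/2}(\Gamma,\R)\to\Pi_-C^{1/2}(\Gamma)\times\R,\qquad
(s,x)\mapsto\bigl(\Pi_-[c_{s,z}(x(z))],\ x(1)\bigr).
\]
It sends $(s,x_{s,t})$ to $(0,t)$. Its derivative in $x$ there is
$v\mapsto(\Pi_-(mv),v(1))$, where $m(z)=c'_{s,z}(x_{s,t}(z))$. Deforming
$x_{s,t}$ to the constant $R$ shows that $m$ has winding number zero. So
$m=rh$, with $r>0$ smooth and $h$ smooth and invertible in $A$. For
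$\psi\in\Pi_-C^{1/2}(\Gamma)$, the equation $\Pi_-(mv)=\psi$ says that
$rv-\psi/h\in A$. Its real solutions are given by
\[
rv=2\Re\Pi_-(\psi/h)+\lambda,\qquad\lambda\in\R,
\]
and $v(1)$ determines $\lambda$. So the derivative is invertible. The implicit
function theorem gives solutions $x$ for all nearby $(s',t')$, depending
continuously on $(s',t')$. The corresponding functions $c_{s',z}(x(z))$ belong
to $A$ and take their boundary values on $T_{s',z}$. They omit $p$ in
$\Delta$, being close to $u_{s,t}$. By the uniqueness in (B), they are the
functions $u_{s',t'}$. This completes the proof of Lemma \ref{RH}. \qed

\end{document}
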